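\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}\newcommand{\pa}{\partial}\newcommand{\R}{\mathbb R}
\newcommand{\sa}{\mathsf a}\newcommand{\sbb}{\mathsf b}\newcommand{\sS}{\mathsf S}
\newcommand{\cD}{\mathcal D}\newcommand{\cI}{\mathcal I}\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\begin{document}
\title{Asymptotic completeness in the energy space for the critical
nonlinear Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove modified scattering, in the energy norm, for every finite energy
solution of the defocusing cubic Klein-Gordon equation on the line. No
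smallness, spatial weight or extra regularity is assumed. On null lines the
equation is a quintic perturbation of the sinh-Gordon equation, and an
interaction Morawetz estimate shows that the perturbation has a finite total
effect on the scattering matrix.
\end{abstract}

\section{Introduction}
The problem studied here is the long time behavior of real solutions of
\begin{equation}\label{kg}
\square v+v=-\beta v^3,\qquad \beta>0,\qquad \square=\pa_t^2-\pa_x^2 .
\end{equation}
Data in $H^1\times L^2$ give a global solution with conserved energy
$E=\frac12\int (v_t^2+v_x^2+v^2+\frac\beta2v^4)\,dx$. A dispersing wave has
size $t^{-1/2}$, so the potential $\beta v^2$ just fails to be integrable in
time. In the coordinates $t=\rho\cosh y$, $x=\rho\sinh y$, a localized free
wave behaves like $\rho^{-1/2}A(y)\cos(\rho+\theta_0(y))$. For small, smooth,
compactly supported data Delort \cite{D} proved that the nonlinearity adds a
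logarithm,
\begin{equation}\label{old}
v\sim\rho^{-1/2}A(y)\cos\big(\rho+\tfrac38\beta A(y)^2\ln\rho+\theta_0(y)\big),
\end{equation}
and Lindblad and Soffer \cite{LS2} derived this from an ODE in $\rho$. They had
already constructed solutions with prescribed asymptotics of any size
\cite{LS1}, and in \cite[Remark 1.1]{LS2} they asked for more general data.
Hayashi and Naumkin \cite{HN} and Stingo \cite{St} replaced compact support by
smallness in weighted Sobolev spaces.

These proofs depend on weights, which give pointwise decay. Without weights,
Ifrim and Tataru \cite{IT2} obtained spacetime bounds for small solutions of
cubic equations with a phase rotation symmetry. Chen \cite{C} recently found
the asymptotics of all $L^2$ solutions of the integrable defocusing cubic
Schr\"odinger equation. For \eqref{kg} neither integrability nor a conserved
mass is available. Our aim is to assume nothing except finite energy.

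\begin{theorem}\label{main}
Let $v$ solve \eqref{kg} with data in $H^1\times L^2$. There are a unique
$A(y)\ge0$ and a real function $\theta(t,y)$ such that, with
$\phi=\rho+\theta(t,y)$,
\begin{equation}\label{asym}
\big\|(v_t,v_x,v)-\mathbf 1_{|x|<t}\,\rho^{-1/2}A(y)
(-\cosh y\sin\phi,\ \sinh y\sin\phi,\ \cos\phi)\big\|_{L^2(dx)}\to0
\end{equation}
as $t\to\infty$. Moreover $\int A^2\cosh y\,dy=2E$, and for all $\gamma>0$ and
$\sigma\in\R$,
\begin{equation}\label{drift}
A(y)\Big(e^{i\theta(\gamma t,\,y+\sigma/\sqrt t)}
-e^{i\theta(t,y)+\frac38i\beta A(y)^2\ln\gamma}\Big)\to0
\quad\text{in }L^2(\cosh y\,dy).
\end{equation}
\end{theorem}

Thus the amplitude converges and carries all the energy. The phase is
asymptotically constant across each wave packet, and it rotates at the rate
given by \eqref{old}.

\begin{remark}
We do not claim that $\theta-\frac38\beta A^2\ln t$ converges. The
corresponding statement is false for the Schr\"odinger equation with unweighted
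data \cite{C}. We expect the same here, but do not prove it.
\end{remark}

For the proof we multiply $v$ by a constant so that $\beta=2/3$, assume
$v\not\equiv0$, and use the null coordinates
$$s=\tfrac12(t-x),\quad r=\tfrac12(t+x),\qquad \square=\pa_r\pa_s,\quad
\rho=2\sqrt{rs},\quad k=e^{-y}=\sqrt{s/r}.$$
The equation becomes
\begin{equation}\label{shg}
v_{rs}+\tfrac12\sinh2v=F,\qquad F=\tfrac2{15}v^5+O(v^7).
\end{equation}
Sections 2 and 3 give spacetime bounds and show that $v$ mostly has a single
local frequency. In Sections 4--6 we follow the scattering matrix of the
sinh-Gordon Lax operator. We only know that $v^6$ is integrable, not $|v|^5$,
and the local frequency supplies the missing power. We also exclude
concentration and escape to infinite frequency. Section 7 recovers $v$ from
the limiting scattering matrix.

Several ideas are borrowed. The functional in Section 2 is a relativistic form
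of the interaction Morawetz functionals of \cite{CGT,PV,IT2}, and its
derivative is the determinant of a stress tensor, as in \cite{Se}. Following
scattering data under a perturbed flow is the method of \cite{DZ}, and
imaginary spectral parameters are used as in \cite{KVZ}. In Section 7 we freeze
the scattering matrix at a Lebesgue point, compare with the model of Its
\cite{I}, and conclude by a conservation law. This scheme, and the harmonic
majorant in Lemma \ref{hardy}, appear in \cite{C}. Testing with wave packets
comes from \cite{IT1}.

Constants may depend on $E$. We write $\|\cdot\|_p$ for spacetime norms,
$D=-i\pa_r$ with symbol $\xi$, and $u^\sharp$ for the Hardy--Littlewood maximal
function in $r$.

\section{Energies on null lines and the spacetime estimates}
Put $p=v_s$, $q=v_r$, $f(v)=v+\frac23v^3$ and $h=v^2+\frac13v^4$. Then
$|v|\les1$, $q_s=p_r=-f(v)$ and
\begin{equation}\label{cons}
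\pa_sq^2+\pa_rh=0,\qquad \pa_rp^2+\pa_sh=0 .
\end{equation}
Let $P_+=\frac12\int(q^2+h)\,dx$ and $P_-=\frac12\int(p^2+h)\,dx$ at $t=0$, so
$P_++P_-=2E$.

\begin{lemma}\label{flux}
On every null line, $\int q^2dr=\int h\,ds=P_+$ and
$\int p^2ds=\int h\,dr=P_-$. For bounded $J$, $\int_J(p^2+h)\,ds\to0$ as
$|r|\to\infty$.
\end{lemma}
\begin{proof}
Integrating \eqref{cons} over characteristic triangles gives the identities
with $\le$ in place of $=$. In particular $v$ is uniformly continuous. Let
$\chi(s)$ be a cutoff and $\nu(r)$ the $L^2$ norm of $v(\cdot,r)$ on an interval
containing its support. Then $\nu\in L^2$, $\nu\to0$, and
$\|\chi v^3\|_{L^2_s}\les\nu^2$ by Sobolev's inequality. Let $\Pi$ project to
$s$-frequencies above $N\ge1$. Since $\Pi(\chi v)_s$ is orthogonal to $\chi v$,
we have $|\pa_r\|\Pi\chi p\|_{L^2_s}^2|\les\nu^2$ uniformly in $N$. Also
$\|(1-\Pi)\chi p\|_{L^2_s}\les N\nu$. Choose $R$ with $\int_{|r|>R}\nu^2$ small,
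and then $N$ with $\Pi\chi p$ small at $r=\pm R$. This gives the last claim.
The remaining flux through the far side of a large triangle is bounded by the
tail of the initial energy, so equality holds.
\end{proof}

Choose an even $\chi_0\sim\langle x\rangle^{-4}$ with integral one, compactly
supported Fourier transform and $|\chi_0^{(j)}|\les_j\chi_0$. For example,
convolve $\langle x\rangle^{-4}$ with the square of a band limited Schwartz
function. Let $[u]$ be the convolution of $u$ with
$L^{-2}\chi_0(s/L)\chi_0(r/L)$, where $L$ is a large constant. If $u\ge0$, each
derivative of $[u]$ gains a factor $1/L$, and translation by $Y$ changes $[u]$
by a factor at most $C\langle Y/L\rangle^8$. Set
$$a=[q^2],\quad b=[p^2],\quad c=[h],\quad Q=[pq],\quad G=ab-Q^2\ge0 .$$
Then $a_s=-c_r$ and $b_r=-c_s$. From
$pq=\frac12(v^2)_{rs}+v^2+\frac23v^4$ we get
\begin{equation}\label{Q}
Q=c+\tfrac12c_{rs}+g,\qquad g=\tfrac13[v^4]-\tfrac16[v^4]_{rs}\sim[v^4].
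\end{equation}
Hence $Q\sim c$, and $H=ab-(c+\frac12c_{rs})^2$ satisfies
$H\sim G+c[v^4]\gtrsim G+c^3$. Define
$$\Gamma=\frac ca\,c_r^2+\frac cb\,c_s^2,\qquad \cD=H+\Gamma,\qquad
\cI(s)=\iint_{r<r'}a(s,r)c(s,r')\,dr\,dr',$$
and write $\langle\cI\rangle_{S,T}=\pi^{-1}\int\cI(S+T\sigma)(1+\sigma^2)^{-1}d\sigma$.

\begin{lemma}\label{mor}
If $T\ge L$ and $S_2\ge S_1+T$, then
$$\int_{S_1}^{S_2}\!\!\int(\cD+c_{rs}^2)\,dr\,ds\le
C\big(\langle\cI\rangle_{S_2,T}-\langle\cI\rangle_{S_1,T}\big)+C'P_-/T,$$
with constants depending only on $\|v\|_\infty$. In particular
$\iint(\cD+c_{rs}^2)\les P_+P_-$, and $\cI$ has a limit as $s\to\infty$.
\end{lemma}
\begin{proof}
We have $\Gamma=-cc_ra_s/a-cc_sb_r/b\les c^2/L^2$ and $\sqrt{ab}/c\les1+H/c^2$.
Therefore
\begin{equation}\label{cc}
2|c_rc_s|\le\sqrt{b/a}\,c_r^2+\sqrt{a/b}\,c_s^2=\sqrt{ab}\,\Gamma/c\les\cD .
\end{equation}
Let $\pi\omega(s)=\arctan\frac{s-S_1}T-\arctan\frac{s-S_2}T$. Then
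$|\omega'|\les\omega/T$, $\int\omega'^2/\omega\les1/T$, and
$\iint\omega\cD<\infty$. Since $c$ is band limited, $Lc_{rs}$ is the convolution
of $c_r$, and also of $c_s$, with a Schwartz kernel of scale $L$. Multiply the
two representations, and move the slowly varying factors $\sqrt{a/b}$ and
$\omega$ through the kernels. By \eqref{cc},
\begin{equation}\label{band}
\iint\omega c_{rs}^2\les L^{-2}\iint\omega\cD .
\end{equation}
By Lemma \ref{flux}, $b\to0$ as $|r|\to\infty$, and so
\begin{equation}\label{Ip}
\cI'=\int(ab-c^2)\,dr=\int\big(H+\tfrac14c_{rs}^2-c_rc_s\big)\,dr .
\end{equation}
The last term has no sign. To treat it put $\mathcal L=\ln(ab/c^2)$ and compute
\begin{align*}
\Gamma+2c_rc_s&=-cc_r\,\pa_s\ln(a/c)-cc_s\,\pa_r\ln(b/c)\\
&=\tfrac12(c^2)_{rs}\mathcal L
-\pa_s\big(cc_r\mathcal L+\tfrac12c^2\pa_r\ln(b/c)\big)
+\pa_r\big(\tfrac12c^2\pa_s\ln(b/c)\big).
\end{align*}
Since $e^{\mathcal L}=(1+c_{rs}/2c)^2+H/c^2$, we have
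$|\mathcal L|\les|c_{rs}|/c+H/c^2$. Thus
$|(c^2)_{rs}\mathcal L|\les c_{rs}^2+L^{-2}\cD$, and the two fluxes are
$O((c^2+H)/L)$. Integrating against $\omega$ and using \eqref{band} and
\eqref{Ip},
$$\iint\omega(H+\tfrac12\Gamma)\le-\int\omega'\cI\,ds
+CL^{-2}\iint\omega\cD+C\iint|\omega'|c^2 .$$
Take $L$ large and use
$|\omega'|c^2\le\varepsilon\omega c^3+C_\varepsilon c\,\omega'^2/\omega$. This
proves the inequality. Finally $0\le\cI\le P_+P_-$, and $\cI'\in L^1$ by
\eqref{cc} and \eqref{Ip}.
\end{proof}

The boosted solution $v(2^js,2^{-j}r)$ has $P_\pm$ replaced by $2^{\mp j}P_\pm$.
Its quantities, pulled back to the original coordinates, will carry the index
$j$. Thus $\iint\cD_j\les1$ uniformly in $j$.

For a constant $\tau>0$ put $e=p-\tau q$. Then
\begin{equation}\label{ell}
(1+\tau\pa_r^2)v=-e_r-\tfrac23v^3,\qquad [e^2]=G/a+a(\tau-Q/a)^2 .
\end{equation}
Each of $u=v,q,e$ satisfies $|u_{rs}|\les|u|$. If a kernel $\varkappa(r)$ and its
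derivative are rapidly decreasing measures, then
$\pa_s(\varkappa'*u)=\varkappa*u_{rs}$. Sobolev's inequality in $s$ gives
\begin{equation}\label{fix}
\int_{r-1}^{r+1}|\varkappa'*u(s,\cdot)|^2\les[u^2](s,r).
\end{equation}
In particular $|\varphi(D)u|^2\les[u^2]$ for
$\varphi\in C_c^\infty(\R\setminus0)$. In the same way, at fixed $s$,
\begin{equation}\label{fix2}
\int_{r-1}^{r+1}v^2\les b+c,\qquad\int_{r-1}^{r+1}q^2\les a+c .
\end{equation}
Below, $v_j$ is any smooth Fourier cutoff of $v$ to
$2^{j-1}\le|\xi|\le2^{j+1}$, and $v_{\le l}$ is any cutoff to
$|\xi|\le2^{l+1}$, with the usual symbol bounds.

\begin{lemma}\label{st}
\begin{itemize}
\item[(a)] $v\in L^6(\R^2)$. Hence $v\to0$ at infinity, and
$\sup_rv^8\les\|v\|_{L^6_r}^6\in L^1_s$.
\item[(b)] $\|v_{\le l}\,v_j\|_2\les_{l_0}2^{l-j}$ for $l\ge l_0$ and $j\ge l+5$.
\item[(c)] If $U_i=\varphi_i(2^{-j}D)v$ with
$\varphi_i\in C_c^\infty(\R\setminus0)$, then
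$$\|U_1\pa_r^2U_2-U_2\pa_r^2U_1\|_{L^2(s\ge S)}^2\les2^{4j}\iint_{s\ge S}(G_j+v^6).$$
\item[(d)] $\|v_j\|_8^4\les2^{-j}$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a point, take $\tau=Q/a\sim c/a$ there, so that $[e^2]=G/a$, and work on the
unit square around it.

(a) By symmetry assume $a\ge b$. Then $c\les a\les1$ and $ab\les c^2+G$. Let
$\|\cdot\|$ be the $L^2$ norm in $r$ on the square and $m=\sup_rv^2$. By
\eqref{fix2}, $m^2\les(b+c)a$. If $G\ge c^2$, this gives
$\iint v^6\les c(b+c)a\les G$. If $G\le c^2$, then $\|v\|^2\les c$, and the
identity $\pa_r(p^2+\tau h)=-2ef(v)$ gives
$m\les c+\tau^{-1}\|e\|^2+\tau^{-1}c^{1/2}\|e\|$. As $m\les1$,
$$\iint v^6\les c\int m^2ds\les c^3+(c\tau^{-1}+c^2\tau^{-2})G/a\les c^3+G.$$
Now integrate over the point. The last claim follows from
$\sup_rv^4\le4\int|v^3q|\,dr$.

(b) Boost so that $l=0$; still $a\les_{l_0}1$. On the square,
$\|v_{\le0}v_j\|_{L^2}\le\|v_{\le0}\|_{L^2_sL^\infty_r}\|v_j\|_{L^\infty_sL^2_r}$.
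The squares of these factors are $O(c)$ and $O(4^{-j}(a+c))$. If $\tau\le1/16$,
then $c\les a$, and inverting \eqref{ell} on the support of the first cutoff
improves the first bound to $G/a+[v^6]$. If $\tau\ge1/16$, we invert on the
support of the second cutoff and use
$\pa_sv_j=-\pa_r^{-1}(v_j+\frac23(v^3)_j)$. This improves the second bound to
$4^{-j}(\tau^{-2}G/a+[v^6])$. In both cases the product is
$O(4^{-j}(G+[v^6]))$.

(c) Boost so that $j=0$, and let $T_i=\pa_r\varphi_i(D)$. The expression
$T_1p\,T_2q-T_1q\,T_2p$ is unchanged when $p$ is replaced by $e$. So it is
$O(G^{1/2})$ by \eqref{fix}. It remains to insert $T_iq=\pa_r^2U_i$ and
$T_ip=-U_i-\frac23\varphi_i(D)v^3$.

(d) Boost so that the frequency is one, and let $z$ be the positive frequency
part of $v_j$. Then $\int|z|^2dr\les2^{-j}$. The symbol of $\pa_r|z|^2$ is a
smooth compactly supported multiple of $\xi_1^2-\xi_2^2$. Expanding that
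multiple in a Fourier series, (c) gives $\|\pa_r|z|^2\|_2\les1$. Now apply
$\|u\|_{L^4}^2\les\|u\|_{L^1}\|u'\|_{L^2}$ in $r$ to $u=|z|^2$. The treatment of
the negative frequency part is the same.
\end{proof}

\section{The local frequency estimate}
Lemma \ref{mor} controls the variation of $Q/a$ over unit distances. We need it
over the longer distance on which the Lax operator is close to the free one.

\begin{lemma}\label{whit}
There is $\mathfrak B\in L^1(\R^2)$ with the following property. For each $s$
there are constants $\tau_I>0$ and a partition of unity $\chi_I(r)$, supported
in intervals $I$ of bounded overlap and length $d=d_I\gtrsim1$, such that
$|\chi_I'|\les1/d$, $d\int_Ia\le1$ and
\begin{equation}\label{budget}
d\sup_Ic^3+d^{-2}\int_I[(p-\tau_Iq)^2]\,dr+\tau_I^3d^{-5}\le\int_I\mathfrak B\,dr .
\end{equation}
\end{lemma}
\begin{proof}
For two points $r,r'$ at the same $s$, let a prime denote evaluation at $r'$.
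Let $d=|r-r'|$, and let $M$ and $\tilde M$ be the integrals of $a$ and $c$
between the points. With $\tau=Q/a$, set
\begin{gather*}
B=ab'+a'b-2QQ'\ge a'\big(G/a+a(\tau-\tau')^2\big),\\
\Omega=\psi(Md)/d,\qquad\psi(x)=xe^{-2x}.
\end{gather*}
Since $Md$ grows at least linearly in $d$, we have $\int\Omega\,dr'\les1$ and
$\int\Omega\,dr\les1$. We claim that
\begin{equation}\label{B}
\iiint\Omega B\,dr\,dr'ds<\infty .
\end{equation}

Restrict to $r'=r+d$ with $0<d<d_0$ and to a bounded range of $s$, so that the
integral is finite. Our bounds will be independent of these restrictions. Take
derivatives at fixed $d$, and write $\Delta u=u'-u$ and $\delta=\Delta c$. By
\eqref{Q},
$$B=G+G'-(\Delta a\,\Delta b-\delta^2)+\delta\delta_{rs}
+2\delta\,\Delta g+(\Delta(Q-c))^2 .$$
The terms $G$, $G'$ and the last two are bounded by the sum of the values of
$C(\cD+c_{rs}^2+[v^6])$ at the two points, so they are harmless. Next,
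$$\Omega(\Delta a\,\Delta b-\delta^2)
=\pa_r(\Omega M_s\tilde M)-\pa_s(\Omega M_r\tilde M),$$
whose boundary terms are $O(P_+P_-)$. Since $M_s=-\delta$ and $M_r=\Delta a$,
$$\Omega\delta\delta_{rs}=\pa_s(\Omega\delta\delta_r)
+\tfrac13\pa_r\big(\dot\psi(Md)\delta^3\big)
-\Omega\delta_r\delta_s-\tfrac13d\,\ddot\psi(Md)\,\Delta a\,\delta^3 ,$$
where dots denote derivatives of $\psi$. The boundary terms are again bounded.
From $ab'\les B+cc'$ and $\Gamma\les c^2$ we get
$|c_rc_s'|^2\les\Gamma\Gamma'+B(\Gamma\Gamma')^{1/2}$, and likewise with the
points exchanged. With \eqref{cc} this gives
$|\delta_r\delta_s|\le\frac12B+C(\cD+\cD')$.

The last term is at most $Cde^{-Md}(a+a')(c^3+c'^3)$. The mixed products are
harmless because $\int de^{-Md}a'\,dr'\le1$ and $\int de^{-Md}a\,dr\le1$. For
$ac^3$, put $\omega_1=\int e^{-Md}dr'$ and $\omega_2=\int de^{-Md}dr'$. Then
$\omega_1^2\le2\omega_2$ and $\pa_r\omega_1\ge a\omega_2-1$. Integrating by parts
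in $r$,
$$\int ac^3\omega_2\le\int c^3-3\int c^2c_r\omega_1
\le\int c^3+C\Big(\int ac^3\omega_2\Big)^{1/2}\Big(\int\Gamma\Big)^{1/2}.$$
So $\int ac^3\omega_2\les\int\cD$. The term $a'c'^3$ is symmetric, and \eqref{B}
follows.

Now define $\ell(r)$ by $\ell\int_{r-\ell}^{r+\ell}a=1$. This function is
$1$-Lipschitz and at least $1/P_+$. Take a Whitney partition with intervals
$I=[r_I-\ell/4,r_I+\ell/4]$, where $\ell=\ell(r_I)$. Let $\tau_I$ be a median of
$\tau$ for the measure $a\,dr$ on $W=[r_I-\ell,r_I+\ell]$, whose mass is $1/\ell$.
For $r\in I$, the points $r'\in W$ with $|\tau-\tau'|\ge|\tau-\tau_I|$ and
$M\ge1/(8\ell)$ have mass at least $1/(4\ell)$. Hence by \eqref{ell},
$$\ell^{-2}[(p-\tau_Iq)^2](r)\les\int\Omega B\,dr'.$$
Also $\int_Wc\gtrsim\tau_I/\ell$, so $c^\sharp\gtrsim\tau_I\ell^{-2}$ on $I$.
Finally $\int_I|\pa_rc^{3/2}|\les(\int_Ia)^{1/2}(\int_I\Gamma)^{1/2}$, which gives
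$\ell\sup_Ic^3\les\int_I\cD$. We may take
$\mathfrak B=C(\cD+\int\Omega B\,dr'+(c^\sharp)^3)$.
\end{proof}

\section{The scattering matrix}
Let $u$ be real and bounded, with $u(s,\cdot)\in H^1$ compactly supported, and
put $\cF=u_{rs}+\frac12\sinh2u$. With the Pauli matrices $\sigma_1,\sigma_3$,
the sinh-Gordon Lax pair
$$\mathcal U=\tfrac{i\lambda}2\sigma_3+u_r\sigma_1,\qquad
\mathcal V=\tfrac i{2\lambda}e^{2u\sigma_1}\sigma_3$$
satisfies $\mathcal U_s-\mathcal V_r+[\mathcal U,\mathcal V]=\cF\sigma_1$. Put
$\Theta=\lambda r+s/\lambda$. Let $\psi^\pm$ be the solutions of
$\psi_r=\mathcal U\psi$ that equal $e^{i\Theta/2}(1,0)$ near $r=+\infty$ and
$e^{-i\Theta/2}(0,1)$ near $r=-\infty$, respectively. Set
\begin{gather*}
\sa=\det(\psi^+,\psi^-),\qquad\Psi=(\psi^+,\psi^-)/\sa,\qquad
\cM=\Psi e^{-i\Theta\sigma_3/2},\\
m=\psi^-_1/\psi^-_2,\qquad m_+=\psi^+_2/\psi^+_1 .
\end{gather*}
For real $\lambda$ write $\psi^*=\sigma_1\bar\psi$. Then
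$\psi^-=\sa\psi^{+*}+\sbb\psi^+$ with $|\sa|^2-|\sbb|^2=1$, and
\begin{equation}\label{jump}
\Psi^*=\Psi\sS,\qquad
\sS=\frac1{\bar\sa}\begin{pmatrix}-\sbb&1\\1&\bar\sbb\end{pmatrix},\qquad
\det\sS=-\sa/\bar\sa .
\end{equation}
We use the following standard facts, valid for compactly supported real $L^2$
potentials \cite{FT}. In $\im\lambda\ge0$ the functions $\sa$ and $\cM$ are
bounded and analytic, and $|\sa|\ge1$. On $\R$ the function $|\sa|$ is even, and
\begin{equation}\label{trace}
\ln\sa(\lambda)=\int mu_r\,dr=\frac1{\pi i}\int\frac{\ln|\sa(\xi)|}{\xi-\lambda}\,d\xi,
\qquad\int\ln|\sa|\,d\xi=\pi\int u_r^2\,dr .
\end{equation}
The identity $\pa_r(|\psi_2|^2-|\psi_1|^2)=\im\lambda\,|\psi|^2$ gives
$|m|,|m_+|<1$ and $|\psi_2^-e^{i\Theta/2}|\ge1$.

Write $\{\psi,\tilde\psi\}=\psi_1\tilde\psi_1-\psi_2\tilde\psi_2$. The function
$\dot\psi=\psi^-_s-\mathcal V\psi^-$ vanishes near $-\infty$ and solves
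$\dot\psi_r=\mathcal U\dot\psi+\cF\sigma_1\psi^-$. So for each solution $\psi$,
\begin{equation}\label{dot}
\det(\psi,\dot\psi)(r)=\int_{-\infty}^r\cF\{\psi,\psi^-\}\,dr' .
\end{equation}
Letting $r\to\infty$, and arguing symmetrically for $\psi^+$, we obtain
\begin{equation}\label{evol}
\pa_s\Big(\frac1\sa,\frac\sbb\sa,\frac{\bar\sbb}\sa\Big)
=\frac1{\sa^2}\int\cF\,\big(-\{\psi^+,\psi^-\},-\{\psi^-,\psi^-\},\{\psi^+,\psi^+\}\big)\,dr .
\end{equation}
The first component also holds for $\im\lambda>0$.

\begin{lemma}\label{hardy}
If $|k|$, $\kappa>0$ and $\int_{r-1/\kappa}^r|u|$ are bounded, then
$$\int_\R|\cM(r,\lambda)|^2\frac{\kappa\,d\lambda}{\kappa^2+(\lambda-k)^2}\les1 .$$
\end{lemma}
\begin{proof}
For real $\lambda$ we have $\sa=\psi_1^+\psi_2^-(1-mm_+)$,
$|\psi_2^-|^{-2}=1-|m|^2$ and $|\psi_1^+|^{-2}=1-|m_+|^2$. Hence
$|\cM|^2\le4\re\frac{1+mm_+}{1-mm_+}$. The right side is positive and harmonic
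in the upper half plane, so the integral is at most $C/(1-|m(r,k+i\kappa)|)$.
The function $\varphi=e^{-u\sigma_1}\psi$ satisfies
\begin{equation}\label{gauge}
\varphi_r=\tfrac{i\lambda}2\big(\sigma_3+O(|u|)\big)\varphi .
\end{equation}
So at $\lambda=k+i\kappa$ the size of $\psi^-$ changes by a bounded factor on
$[r-1/\kappa,r]$. Therefore
$|\psi^-_2|^2-|\psi^-_1|^2\ge\kappa\int_{r-1/\kappa}^r|\psi^-|^2\gtrsim|\psi^-(r)|^2$,
that is, $1-|m|^2\gtrsim1$.
\end{proof}

For general $u(s,\cdot)\in H^1$ we use the truncations $u^R=\chi(r/R)u$, where
$0\le\chi\le1$ is a cutoff equal to one on $[-1,1]$. The next lemma belongs to
the $L^2$ theory of \cite{SW}, and we include the short proof.

\begin{lemma}\label{trunc}
As $R\to\infty$, $\sS$ converges locally in measure and $\ln|\sa|$ converges in
$L^1_{\rm loc}$. The limits define $\sS$ and $\sa$ for $u$.
\end{lemma}
\begin{proof}
For $R\ge R_0$ the transfer matrix is the product of a core, coming from
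$[-R_0,R_0]$, and two tails whose potentials are small in $L^2$. By
\eqref{trace} the core is bounded in measure. By \eqref{trace} and Kolmogorov's
weak type inequality for the conjugate function, the tails tend to the identity
in measure as $R_0\to\infty$. Moreover $\ln|\sa|$ is at most $\ln4$ plus the sum
of the same quantity for the three factors. This gives uniform integrability.
\end{proof}

We apply this to $u=v$ and to a correction of $v$ constructed in Section 6. The
source of $u^R$ differs from $\cF$ by $(\chi-1)\cF+R^{-1}\chi'u_s$ and a term
$O(|u|^3)$ supported in $|r|\ge R$. So in both cases, by Lemma \ref{flux},
\begin{equation}\label{FR}
\cF^R\to\cF\quad\text{in }L^1([s_1,s_2]\times\R).
\end{equation}

\section{The high frequency estimate}
\begin{lemma}\label{late}
$\iint_{s\ge2^{5j/2}}\cD_j\to0$ as $j\to\infty$.
\end{lemma}
\begin{proof}
Put $\Phi=\int_{-\infty}^rq^2$ and $\cI_*=\int\Phi h\,dr$, so that $\Phi_s=-h$ and
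$\Phi_r=q^2$. For $j\ge0$, $\cI_j(s)$ is an average of
$\int\Phi(X-Y)h(X-Y')\,dr$, where $X=(s,r)$ and the shifts have mean size $2^j$
in $s$ and $2^{-j}$ in $r$. We replace $Y$ by $Y'$ one coordinate at a time. By
Lemma \ref{st}(a), $\|h\|_{L^2_r}^2\in L^2_s$ and $\|h\|_{L^\infty_r}\in L^4_s$.
So the errors are $O(2^j)$ in $L^2_s$ and $O(1)$ in $L^4_s$. Removing the common
shift costs $O(2^j/T)$ in the average $\langle\cdot\rangle_{S,T}$. Thus
$$|\langle\cI_j-\cI_*\rangle_{S,T}|\les2^jT^{-1/2}+T^{-1/4}.$$
Take $T=2^{9j/4}$, and use this estimate both for $j$ and for $0$. It shows that
$\langle\cI_j\rangle_{S,T}\to\cI_0(\infty)$ uniformly for $S\ge2^{5j/2}$. Now apply
Lemma \ref{mor} to the boosted solution. Its error term is $O(4^j/T)$.
\end{proof}

Fix a sequence $s\to\infty$ along which the measures
$\ln|\sa(s,\lambda)|\,d\lambda$ of $v$ converge vaguely to an even measure $\mu$.

\begin{lemma}\label{tight}
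$\mu((0,\infty))=\pi P_+/2$.
\end{lemma}
\begin{proof}
At $\lambda=iN$ we have $m=\tanh\vartheta_-$ and $m_+=\tanh\vartheta_+$, where
$\pa_r\vartheta_\mp\pm\frac N2\sinh2\vartheta_\mp=q$. Since
$(\frac12\sinh2\vartheta)'\ge1$, the maps $q\mapsto\vartheta_\pm$ have Lipschitz
constant $1/N$ on $L^2$, and $\vartheta_\pm^2\les1/N$. By \eqref{trace},
$\ln\sa(iN)=\int q\tanh\vartheta_-$ is locally Lipschitz in $q\in L^2$. Also
$N\ln\sa(iN)\to P_+$ as $N\to\infty$ for fixed $s$, and along our sequence
$$\pi N\ln\sa(s,iN)\to\int\frac{N^2}{N^2+\lambda^2}\,d\mu .$$
We have $N\ln\sa(iN)=N\int v\,(Nm-q(1-m^2))\,dr\les N$, so $\mu(\{0\})=0$. It
therefore suffices to prove that, with $N=2^n\to\infty$,
\begin{equation}\label{goal}
\sup_{s\ge0}|N\ln\sa(s,iN)-N\ln\sa(0,iN)|\to0 .
\end{equation}

By \eqref{evol} and \eqref{FR},
$\pa_s\ln\sa=\int F\tanh(\vartheta_--\vartheta_+)\,dr$. Put
$U=(N^2-\pa_r^2)^{-1}v$ and $\vartheta=|\vartheta_+|+|\vartheta_-|$. The equations
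for $\vartheta_\pm$ give
$$N\tanh(\vartheta_--\vartheta_+)=2N^2U_r
+O\big(N\vartheta^3+N^2e^{-N|\cdot|}*\vartheta^3\big)$$
and $\|\vartheta\|_6\les\sum_\pm\|(N\pm\pa_r)^{-1}q\|_6\to0$. As
$N\vartheta^2\les1$, the remainder contributes $O(\|v\|_6^5\|\vartheta\|_6)\to0$.
Against the part of $F$ that is $O(v^7)$ we may replace $N^2U_r$ by $N^2U_r-q$.
The result tends to zero by dominated convergence, since $v^7\in L^1_sL^2_r$ by
Lemma \ref{st}(a). What remains is, after an integration by parts,
$$N^2\int v^5U_r\,dr=\tfrac56N^2\int v^4\,(UU_{rrr}-U_{rr}U_r)\,dr .$$

Split each of the six factors into $v_{\le0}$ and dyadic pieces. Let $j$ and $l$
be the largest and smallest index in a term. The second largest is at least
$j-C$. The multipliers contribute a factor $O(2^j\min(4^{j-n},1,4^{n-l}))$.

Fix a large $K$. If $j-l\ge K$, pair the largest and smallest pieces by Lemma
\ref{st}(b), and put the other four in $L^8$ by Lemma \ref{st}(a),(d). The
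product has $L^1$ norm $O(2^{-j}2^{-(j-l)/4})$. These terms sum to
$O(\sum_{i\ge K}i^52^{-i/4})$, uniformly in $n$.

If $j-l<K$ and $l=0$, the term is $O_K(4^{-n})$. If $j-l<K$ and $l>0$, we claim
that it is $O_K(4^{-|j-n|}\varepsilon_j)$, where $\varepsilon_j\to0$ as
$j\to\infty$. On $s\ge2^{5j/2}$ this follows from Lemma \ref{st}(c),(d) and Lemma
\ref{late}. On $0\le s\le2^{5j/2}$, interpolation between Lemma \ref{st}(d) and
$\|v_j\|_{L^2_r}\les2^{-j}$ gives $\iint|v_j|^6\les2^{-7j/6}$, which also suffices.
Letting $n\to\infty$ and then $K\to\infty$ proves \eqref{goal}.
\end{proof}

\section{The convergence of the scattering matrix}
In this section $J\subset(0,\infty)$ is a compact interval, on which constants
may depend.

\begin{lemma}\label{bv}
There are $\mathfrak m\in L^1(\R)$ and a band limited function $w$, with
$|w|+|w_r|+|w_s|+|w_{rs}|\les[|v|^5]$, such that for $u=v-w$ and $s_1<s_2$
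$$\limsup_{R\to\infty}\int_{s_1}^{s_2}\!\int_J|\pa_s\sS^R|\,d\lambda\,ds
\le\int_{s_1}^{s_2}\mathfrak m\,ds .$$
Here $\sS^R$ is the scattering matrix of $u^R$.
\end{lemma}
\begin{proof}
\emph{The source.} For small $\varepsilon$ write $v=v_-+v_0+v_+$, with smooth even
cutoffs to $|\xi|\le2\varepsilon$, $\varepsilon\le|\xi|\le2/\varepsilon$ and
$|\xi|\ge1/\varepsilon$. Let a tilde denote a wider cutoff, equal to one on all
frequencies within a factor $2^{10}$ of the original support. By Lemma
\ref{st}(a),(b), modulo $L^1(\R^2)$,
$$\tfrac{15}2F=v_0\tilde v_0^4+v_-\tilde v_-^4+v_+\tilde v_+^4 .$$
Outside $s$-frequencies $O(\varepsilon)$, the symbol of $\square+1$ is bounded
below on the spectrum of $\tilde v_+$. So those parts of $v_+$ and $\tilde v_+$
lie in $L^2\cap L^\infty$. Since $v\in L^8$, removing them changes
$v_+\tilde v_+^4$ by an $L^1$ function, and leaves a function with
$s$-frequencies $O(\varepsilon)$. Split this function smoothly at
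$|\xi|\approx4\max J$. On the spectrum of the low part $\square+1$ is invertible,
so we can write $\frac2{15}$ times this part as $(\square+1)w$, with $w$ as
stated. As $wv^2\in L^1$, the source of $u=v-w$ is
$$\cF=\tfrac2{15}v_0\tilde v_0^4+F_1+F_2,\qquad F_1\in L^{6/5},\quad F_2\in L^1,$$
and $F_1$ has no $r$-frequencies in a neighborhood of $\pm J$.

By \eqref{evol} and \eqref{FR} we must bound
$\int_J|\int\cF\{\psi,\tilde\psi\}\,dr|\,d\lambda$, where $\psi,\tilde\psi$ are
columns of the matrix $\Psi$ of $u^R$. Lemma \ref{hardy} gives
$\int_J|\Psi|^2d\lambda\les1$ for every $r$. So any part of the source
contributes at most a constant times its $L^1_r$ norm. This handles $F_2$.

\emph{The nonresonant part.} The form $\{\cdot,\cdot\}$ is invariant under
$e^{-u^R\sigma_1}$. By \eqref{gauge} it is a difference of two terms
$\mathsf x_\pm$ with $(\pa_r\mp i\lambda)\mathsf x_\pm=O(|u||\Psi|^2)$. Moreover
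$|(\pa_r\pm i\lambda)^{-1}F_1|\le\varkappa*|F_1|$ for one kernel
$\varkappa\in L^1$ and all $\lambda\in J$. After an integration by parts, $F_1$
contributes $O(\int(\varkappa*|F_1|)|u|\,dr)$. This is integrable in $s$ because
$u\in L^6$.

\emph{The resonant part.} Use the partition of Lemma \ref{whit}. The intervals
not contained in $[-R,R]$ recede to infinity, so their contribution tends to
zero in $L^1([s_1,s_2])$. Fix one of the others, say $I=[0,d]$, and put
$\tau=\tau_I$ and $k=\tau^{-1/2}$. Let $\|\cdot\|$ be the norm of $L^2(I)$, and set
$$\Lambda=d\sup_Ic^{1/2},\qquad
\epsilon^2=\int_I\big([e^2]+[v^6]+\langle r\rangle^{-4}*v^6\big)\,dr .$$
Let $z$ be the positive frequency part of $\tilde v_0$, so
$\tilde v_0=z+\bar z$. By \eqref{fix}, $|z|^2\les\min(a,c)$. Hence
$|z|\les\Lambda/d$ on $I$ and $\|z\|^2\les1/d$.

Write $v_0=\eta(D)v$. The multiplier of $v_0-\eta(k)\tilde v_0$ is divisible by
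$1-\tau\xi^2$, uniformly in $\tau$. So \eqref{ell} and \eqref{fix} give
$\|v_0-\eta(k)\tilde v_0\|\les\epsilon$. Replacing $\chi_Iv_0\tilde v_0^4$ by
$\eta(k)\chi_I\tilde v_0^5$ therefore costs
$O(\Lambda^3d^{-7/2}\epsilon)=O(d^{-5}\Lambda^6+d^{-2}\epsilon^2)$ in $L^1$. By
\eqref{budget}, the sum of this over $I$ is integrable in $s$.

We may now assume $\eta(k)\ne0$, so $k\sim1$. Put $\Sigma=1+d^{3/2}\epsilon$. By
\eqref{budget}, it suffices to show that $g=\chi_I\tilde v_0^5$ contributes
\begin{equation}\label{cost}
O\big(d^{-5}(\Lambda^6+\Sigma^2)\big).
\end{equation}
If $\Sigma\ge d$, this follows from $\int|g|\les\Lambda^3d^{-4}$. So let
$\Sigma\le d$. Then $\int_I(a+b+c)\les1/d$, because $b\les a+[e^2]$ and
$c\les a+b$. By \eqref{fix2}, $\int_I(|u|+|u_r|)\les1$. Using \eqref{ell} and
\eqref{fix} again, for multipliers that vanish at $\pm k$,
\begin{equation}\label{mono}
\|z_r-ikz\|+\|u_r-ik(z-\bar z)\|\les\Sigma d^{-3/2}.
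\end{equation}

Put $\varpi(\lambda)=\sup_I|\Psi|^2$. By Gronwall's inequality and Lemma
\ref{hardy}, the measure $\varpi\,d\lambda$ on $J$ gives mass $O(1/d)$ to
intervals of length $1/d$. For a function $g$ on $I$ define
$$g^\lambda(r)=\int_r^dg(r')e^{i\lambda(r'-r)}dr',\qquad
\mathcal Q_\lambda(g)=|g^\lambda(0)|+\sup_r\Big|\int_r^du_r\im g^\lambda\Big| .$$
Plancherel's theorem, with Sobolev's inequality on $\lambda$-intervals of length
$1/d$, gives $\int_J|g^\lambda(r)|^2\varpi\,d\lambda\les\|g\|^2$. Hence
\begin{equation}\label{bessel}
\int_J\mathcal Q_\lambda(g)^2\varpi\,d\lambda\les\|g\|^2 .
\end{equation}
The products $\mathsf x=\psi_1\tilde\psi_1$, $\mathsf y=\psi_2\tilde\psi_2$ and
$\mathsf z=\psi_1\tilde\psi_2+\psi_2\tilde\psi_1$ satisfy
$$\mathsf x_r=i\lambda\mathsf x+u_r\mathsf z,\qquad
\mathsf y_r=-i\lambda\mathsf y+u_r\mathsf z,\qquad
\mathsf z_r=2u_r(\mathsf x+\mathsf y).$$
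So for real $g$,
$$\int g\{\psi,\tilde\psi\}=\mathsf x(0)g^\lambda(0)-\mathsf y(0)\overline{g^\lambda(0)}
+2i\int\mathsf z\,u_r\im g^\lambda=O(\varpi\,\mathcal Q_\lambda(g)),$$
because $\mathsf z$ has total variation $O(\varpi)$.

Our $g$ is a real linear combination of the functions
$g_n=\chi_Iz^{(5+n)/2}\bar z^{(5-n)/2}$ with $n=\pm1,\pm3,\pm5$. With
$\tilde g_n=\pa_rg_n-inkg_n$ we have
$$\|g_n\|\les\Lambda^4d^{-9/2},\qquad\|\tilde g_n\|\les\Lambda^4\Sigma d^{-11/2},
\qquad g_n^\lambda=\frac{i\,(g_n+\tilde g_n^\lambda)}{\lambda+nk}.$$
By \eqref{bessel} and Cauchy--Schwarz, the region $|\lambda+nk|\le\Sigma/d$
contributes $O(d^{-5}\Lambda^4\Sigma^{1/2})$. So does the term $\tilde g_n^\lambda$
outside this region. Both are within \eqref{cost}.

There remains $|\lambda+nk|^{-1}\sup_r|\int_r^du_r\re g_n|$, and here there is a
cancellation. The product $\im z\,\re g_n$ contains only terms
$\chi_Iz^j\bar z^{6-j}$ with $j\ne3$. These oscillate, and an integration by parts
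together with \eqref{mono} gives
$$\sup_r\Big|\int_r^du_r\re g_n\Big|\les d^{-6}(\Lambda^6+\Lambda^4\Sigma).$$
The integral of $\varpi/|\lambda+nk|$ over $|\lambda+nk|\ge\Sigma/d$ is
$O(\ln(2+d/\Sigma))=O(d/\Sigma)$. This proves \eqref{cost}.
\end{proof}

From now on $\sS$ and $\sa$ refer to $u=v-w$. Since $w$ and all its derivatives
are in $L^2(\R^2)$, we have $\|w(s)\|_{H^1_r}\to0$. By the Lipschitz bound for
$\ln\sa(iN)$, the function $u$ has the same limit measure $\mu$ as $v$.

\begin{lemma}\label{limit}
$\sS(s)$ converges in $L^1(J)$ to a matrix $\sS_\infty$ of the form
\eqref{jump}, and $d\mu=\ln|\sa_\infty|\,d\lambda$ in the interior of $J$. For
almost every $k\in J$,
\begin{equation}\label{leb}
\frac1\kappa\int_{|\lambda-k|<\kappa}|\sS(s,\lambda)-\sS_\infty(k)|\,d\lambda\to0
\qquad\text{as }s\to\infty,\ \kappa\to0 .
\end{equation}
\end{lemma}
\begin{proof}
By Lemmas \ref{trunc} and \ref{bv}, $\sS(s)$ has bounded variation in $L^1(J)$.
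So it converges, and the essential supremum $\epsilon_j$ of
$|\sS(s)-\sS_\infty|$ over $s\ge j$ decreases to zero in $L^1(J)$. This gives
\eqref{leb} at the common Lebesgue points of $\sS_\infty$ and all $\epsilon_j$
where $\epsilon_j(k)\to0$.

By \eqref{jump}, $|\pa_s\arg\sa|\les|\pa_s\sS|$ for the truncations. Let
$\nu=\mu-\ln|\sa(0,\lambda)|\,d\lambda$. Lemma \ref{bv} and \eqref{trace} then show
that the Hilbert transform of $\nu$ is a measure in the interior of $J$. So the
boundary value of the Cauchy integral of $\nu$, multiplied by a smooth cutoff
supported there, is a measure whose Fourier transform decreases rapidly on a
half line. Subtract an $L^1$ function to make the transform vanish on that half
line. The theorem of F.~and M.~Riesz \cite{K} says that such a measure is
absolutely continuous. Hence so is $\mu$ in the interior of $J$.

Finally, a subsequence of $1/\sa(s,\cdot)$ converges weak-$*$ in $H^\infty$. The
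logarithm of the modulus of the limit is the Poisson integral of $-\mu$. By
Fatou's theorem its boundary modulus is $\exp(-d\mu/d\lambda)$. This shows that
$\sa_\infty$ is finite almost everywhere and identifies the density.
\end{proof}

Since $J$ is arbitrary, we can define $A\ge0$ by $d\mu=\frac\pi4A(y)^2dk$ for
$k=e^{-y}$. Lemma \ref{tight} becomes
\begin{equation}\label{Pplus}
\tfrac12\int A^2e^{-y}\,dy=P_+ .
\end{equation}

\section{The completeness}
\begin{lemma}\label{local}
For almost every $k=e^{-y}\in J$ the following holds. Let $s\to\infty$ along a
sequence, and put $\ell=(2s/k^3)^{1/2}$ and $r=s/k^2+\ell X$. Suppose that
$\ell u$ and $\ell u_r$ are bounded in $L^2(|X|\le K)$, where $K\ge1$. Then every
weak limit of $\ell u_re^{-i\rho}$ is a constant of modulus $A(y)/2$.
\end{lemma}
\begin{proof}
Take $k$ as in \eqref{leb}. By Lemma \ref{trunc} we may replace $u$ by truncations
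with $R\to\infty$ so fast that \eqref{leb} is preserved. Put
$\lambda=k+\zeta/\ell$ and $\Theta_0=kr+s/k$. Then
$$\Theta-\Theta_0\to\Theta_1:=\zeta X+\zeta^2/2,\qquad\Theta_0-\rho\to X^2/2 .$$
The matrix $\cN=e^{-i\Theta_0\sigma_3/2}\cM e^{i\Theta_0\sigma_3/2}$ solves
\begin{equation}\label{N}
\cN_X=\tfrac{i\zeta}2[\sigma_3,\cN]+\begin{pmatrix}0&W\\\bar W&0\end{pmatrix}\cN,
\qquad W=\ell u_re^{-i\Theta_0}.
\end{equation}
Let $H^2$ be the Hardy space of the upper half plane for the measure
$d\zeta/(1+\zeta^2)$. By Lemma \ref{hardy} and \eqref{N}, $\cN(X,\cdot)$ is bounded
in $H^2$. Pass to weak limits of $W$ and $\cN$. The convergence of $\cN$ is locally
uniform for $\im\zeta>0$, so \eqref{N} persists. By \eqref{leb} and \eqref{jump}
the limit satisfies
\begin{equation}\label{rh}
\det\cN=1/\sa_\infty(k),\qquad
\sigma_1\bar\cN=\cN e^{i\Theta_1\sigma_3/2}\sS_\infty(k)e^{i\Theta_1\sigma_3/2}
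\quad(\zeta\in\R).
\end{equation}

We compare this with an explicit solution. Let $\nu=A^2/4$, so that
$|\sa_\infty(k)|=e^{\pi\nu}$. The system
$\Phi'(z)=(\frac{iz}2\sigma_3+\sqrt\nu\,\sigma_1)\Phi$ has solutions $\Phi^\pm$ given
by parabolic cylinder functions,
$$\Phi_1^+=e^{\pi\nu/4}D_{-i\nu}(e^{-\pi i/4}z),\qquad
\Phi_2^-=e^{\pi\nu/4}D_{i\nu}(e^{-3\pi i/4}z).$$
The other components are multiples of $D_{\mp i\nu-1}$ at the same arguments. We
use that $D_p(z)\sim z^pe^{-z^2/4}$ for $|\arg z|\le\pi/4$, and that
$e^{z^2/4}D_p(z)$ is bounded for $|\arg z|\le3\pi/4$ when $-1\le\re p\le0$
\cite[\S\S12.8--12.9]{O}. It follows that
$(\Phi^+,\Phi^-)e^{-iz^2\sigma_3/4}$ is bounded for $\im z\ge0$. On the real line
$|\Phi^\pm_1|^2-|\Phi^\pm_2|^2=\pm1$, and evaluation on the imaginary axis gives
$\det(\Phi^+,\Phi^-)=e^{\pi\nu}$. After multiplying $\Phi^\pm$ by suitable
unimodular constants, we therefore have
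$\Phi^-=\sa_\infty\Phi^{+*}+\sbb_\infty\Phi^+$. Then
$$\cN_0=\sa_\infty^{-1}e^{-iX^2\sigma_3/4}(\Phi^+,\Phi^-)(X+\zeta)\,e^{-i\Theta_1\sigma_3/2}$$
is bounded and analytic in $\zeta$. It satisfies \eqref{rh}, and \eqref{N} with
$W_0=\sqrt\nu\,e^{-iX^2/2}$.

The matrix $\mathcal C=\cN\cN_0^{-1}$ lies in $H^2$, and
$\sigma_1\bar{\mathcal C}\sigma_1=\mathcal C$ on $\R$. So its entries and their
conjugates are all in $H^2$, and $\mathcal C$ is independent of $\zeta$. Insert
$\cN=\mathcal C\cN_0$ in \eqref{N}. The terms linear in $\zeta$ show that
$\mathcal C$ is diagonal, and the diagonal terms show that it is constant. As
$\det\mathcal C=1$, we get $\mathcal C=e^{i\vartheta\sigma_3}$ with $\vartheta$ real.
Hence $W=e^{2i\vartheta}W_0$.
\end{proof}

\begin{proof}[Proof of \eqref{asym}]
Work on a compact range of $y$, with $J$ large enough. Put
$$\mathbf v=(v_t,v_x,v),\quad\mathbf e=(i\cosh y,-i\sinh y,1),\quad
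Z=\rho^{1/2}e^{-i\rho}\Big(v-\frac{iv_t}{\cosh y}\Big).$$
Let $\mathrm{av}_K$ be the mean over $|y'-y|\le Kt^{-1/2}$ at fixed $t$, and define
$$\alpha(t,y)=\mathrm{av}_1Z,\qquad\mathcal E_K=\mathrm{av}_K\,\rho|\mathbf v|^2,\qquad
\mathcal R_K=\mathrm{av}_K\big|\rho^{1/2}\mathbf v-\re(\alpha(t,y)\mathbf e\,e^{i\rho})\big|^2 .$$
Since $dx=\rho\,dy/\cosh y$, we have $\int\mathcal E_K\,dy/\cosh y\le2E+o(1)$. So
$\mathcal E_K$ is bounded outside a set of $y$ of small measure.

Suppose that $\mathcal E_{K'}(t,y_0)$ is bounded along a sequence, with $K'$ large
compared with $K$. By \eqref{cons}, $v$ then satisfies the bounds of Lemma
\ref{local} on the line $s=$ const through $(t,y_0)$. The corresponding squared
norms of $w$ have integral $O(t^{-1/2})$ in $y_0$, since $w,w_r\in L^2(\R^2)$. So
$w$ is negligible for almost every $y_0$ along a subsequence.

Let $\chi$ be a test function, $t_0$ the time of the slice, and
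\begin{equation}\label{packet}
\Xi=\rho^{-1/2}e^{-i\rho}\chi\big(\sqrt{t_0}\,(y-y_0)\big),\qquad
(\square+1)\Xi=-\rho^{-2}(\pa_y^2-\tfrac14)\Xi .
\end{equation}
Apply Green's identity between the slice and the null line. The region has area
$O(t_0)$, and on it $\iint v^2\les1$ and $v\to0$. Therefore
$$\int(v_t\Xi-v\Xi_t)\,dx=2\int q\,\Xi\,dr+o(t_0^{-1/2}).$$
This says that $Z$ on the slice and $-2i\ell qe^{-i\rho}$ on the null line have
the same weak limits. By Lemma \ref{local} these are constants of modulus
$A(y_0)$. Integrating $v_x$ by parts, $\rho^{1/2}e^{-i\rho}\bar{\mathbf e}\cdot\mathbf v$
has the same weak limits as $Z\cosh^2y$. Expanding the square in $\mathcal R_K$,
we conclude that
\begin{equation}\label{meas}
|\alpha|\to A,\qquad\mathcal E_K-\mathcal R_K\to A^2\cosh^2y
\qquad\text{locally in measure.}
\end{equation}

The first limit shows that the reflected solution $v(t,-x)$ has amplitude
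$A(-y)$. Applying \eqref{Pplus} to both solutions and adding,
$$\int A^2\cosh y\,dy=P_++P_-=2E .$$
So Fatou's lemma applied to \eqref{meas} leaves no room for a remainder. It
gives $\mathcal E_K\to A^2\cosh^2y$ in $L^1_{\rm loc}$. Since
$|\alpha|^2+\mathcal R_K\les\mathcal E_K$, it follows that $\mathcal R_K\to0$ in
$L^1_{\rm loc}$ and $|\alpha|\to A$ in $L^2_{\rm loc}$. Moreover
\begin{equation}\label{coh}
|\alpha(t,y')-\alpha(t,y)|^2\les\mathcal R_K(t,y)\qquad
\text{for }|y'-y|\le(K-1)t^{-1/2}.
\end{equation}
With $\theta=\arg\alpha$ this proves \eqref{asym} on every compact range of $y$.
The energy outside a large range is small, by the energy identity, so
\eqref{asym} follows. It implies $|Z|\to A$, so $A$ is unique.
\end{proof}

The same argument applies on the lines $s=$ const to the pair $(q,v)$, because
$\int(q^2+v^2)\,dr\le2E$. It yields a local mean $\alpha(s,y)$ with
$|\alpha|\to A$ in $L^2_{\rm loc}$ such that
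\begin{equation}\label{null}
u\approx z+\bar z,\qquad u_r\approx ik(z-\bar z),\qquad
z=\tfrac12\rho^{-1/2}\alpha(s,y)e^{i\rho}.
\end{equation}
The meaning is that the errors, multiplied by $\rho^{1/2}$, have mean square over
$|y'-y|\le Ks^{-1/2}$ tending to zero in $L^1_{\rm loc}(dy)$, for every $K$.

\begin{proof}[Proof of \eqref{drift}]
By \eqref{coh} it suffices to show that
$\alpha(\gamma t,y)-\gamma^{iA^2/4}\alpha(t,y)\to0$ locally in measure, for
$\gamma>1$. Convergence in $L^2$ does not control $v^3$, so we use the Riccati
variable $m$ in place of $v$.

Take a sequence $t=t_0\to\infty$. Let $s_0$ be the $s$-coordinate of the point
$(t,y_0)$, and put $k=e^{-y_0}$, $\kappa=Kt^{-1/2}$ and $\lambda=k+i\kappa$, where
$K$ is a large integer. Truncate $u$ so far out that the error in \eqref{FR} is
$o(1/t)$ on $s\sim t$. By \eqref{dot},
$$m_r=i\lambda m+u_r(1-m^2),\qquad
m_s=\frac i\lambda\,(m-u-um^2+2u^2m)+\mathcal G,$$
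where $\mathcal G=O(|u|^3)-(\psi_2^-)^{-2}\int_{-\infty}^r\cF\{\psi^-,\psi^-\}$.
Differentiating the second equation and using the first,
\begin{equation}\label{meq}
(\square+1)m=-\frac{2i}\lambda\Big((\pa_r-i\lambda)(um^2)-\pa_r(u^2m)
-uu_rm(1-m^2)\Big)+\pa_r\mathcal G .
\end{equation}
Take $\Xi$ as in \eqref{packet} with $\int\chi=1$, and put
$\mathcal A(s)=\int m_r\Xi\,dr$ for $s_0\le s\le\gamma s_0$. Then
\begin{equation}\label{Ap}
\mathcal A'=\int\big(\Xi\,(\square+1)m-m\,(\square+1)\Xi\big)\,dr,\qquad
(\pa_r+ik)\Xi=O(1/t).
\end{equation}

We first discard $\mathcal G$. By \eqref{leb} and Poisson's formula,
$\sa(s,\lambda)$ stays bounded. Lemma \ref{hardy} applies with $\kappa$ replaced by
$\kappa+u^\sharp(r)$, and comparison of the two Poisson kernels gives
$|\cM(r,\lambda)|^2\les1+u^\sharp(r)/\kappa$. So the integral term in $\mathcal G$
contributes to $\int|\mathcal A'|\,ds$ at most a constant times
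$$\int_{s_0}^{\gamma s_0}\!\!\int|\cF|\,(1+\sqrt t\,u^\sharp)\,
e^{-|r-s/k^2|/\sqrt t}\,dr\,ds .$$
The integral of this expression in $y_0$ is
$O(\iint_{s\sim t}|\cF|(t^{-1/2}+u^\sharp))$. This tends to zero, because
$|\cF|\les|v|^5+[|v|^5]$, $u^\sharp\in L^6$, and $\iint_{s\sim t}|v|^5\les t^{1/4}$ by
interpolation between $L^2$ and $L^6$. The term $O(|u|^3)$ is negligible because
$u\to0$.

Pass to a subsequence. For almost every $y_0$ the contribution of $\mathcal G$
then tends to zero for each $K$. Also \eqref{null} and $|\alpha|\to A$ hold in
mean square over $s_0\le s\le\gamma s_0$. At $s=s_0$ and $s=\gamma s_0$ the weak
limits of the previous proof are available, with $\alpha(t,y_0)$ and
$\alpha(\gamma t,y_0)$ as the constants.

In the variable $X=(r-s/k^2)/\sqrt t$, the function $n=me^{-i\rho}$ satisfies
$|n|\le1$ and
$$n_X=-(K+O(1))n+W-\bar Wn^2,\qquad W=\sqrt t\,u_re^{-i\rho},$$
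on a fixed interval. When $W$ converges weakly to a constant, it follows that
$n=W/K+O(K^{-2})+o(1)$ away from the left endpoint, with $W$ now denoting that
constant. Thus on the support of $\Xi$,
\begin{equation}\label{mz}
m=\frac{ik}\kappa z+O(K^{-2})+o(1),\qquad
\mathcal A=-\frac k{2K}\,\alpha+O(K^{-2})+o(1).
\end{equation}
This holds at both endpoints, and for $s$ outside a set of measure $o(t)$. That
set contributes $o(1)$ to $\int|\mathcal A'|\,ds$, since $|m|\le1$ and \eqref{meq} is
at most quadratic in $(u,u_r)$.

For the other $s$, insert \eqref{null} and \eqref{mz} in \eqref{meq} and
\eqref{Ap}, and move the derivatives onto $\Xi$. Oscillating terms vanish in the
limit, and so does the leading part of $\int m(\square+1)\Xi$, as $\int\chi''=0$. The
large bracket in \eqref{meq} reduces to
$\kappa\bar zm^2-2ik|z|^2m=-ik|z|^2m$. Using $|z|^2=A^2/(4\rho)+o(1/t)$ and
$k\rho=2s$ on the ray, we obtain
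$$\mathcal A'=\frac{iA^2}{4s}\,\mathcal A+\frac{O(K^{-2})+o(1)}t .$$
Integrating and using \eqref{mz} at the endpoints gives
$$|\alpha(\gamma t,y_0)-\gamma^{iA^2/4}\alpha(t,y_0)|\le C/K+o(1).$$
Now let $K\to\infty$. Since $\frac38\beta=\frac14$, this proves \eqref{drift} and
completes the proof of Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{C} X. Chen, \emph{Failure of fixed-profile modified scattering and
generalized modified scattering for the 1D defocusing cubic NLS},
arXiv:2608.02534.
\bibitem{CGT} J. Colliander, M. Grillakis and N. Tzirakis, \emph{Tensor products
and correlation estimates with applications to nonlinear Schr\"odinger
equations}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{DZ} P. Deift and X. Zhou, \emph{Perturbation theory for
infinite-dimensional integrable systems on the line. A case study}, Acta Math.
188 (2002).
\bibitem{D} J.-M. Delort, \emph{Existence globale et comportement asymptotique
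pour l'\'equation de Klein-Gordon quasi lin\'eaire \`a donn\'ees petites en
dimension 1}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001); erratum, 39 (2006).
\bibitem{FT} L. Faddeev and L. Takhtajan, \emph{Hamiltonian methods in the theory
of solitons}, Springer, 1987.
\bibitem{HN} N. Hayashi and P. Naumkin, \emph{The initial value problem for the
cubic nonlinear Klein-Gordon equation}, Z. Angew. Math. Phys. 59 (2008).
\bibitem{IT1} M. Ifrim and D. Tataru, \emph{Global bounds for the cubic nonlinear
Schr\"odinger equation (NLS) in one space dimension}, Nonlinearity 28 (2015).
\bibitem{IT2} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic
defocusing dispersive equations}, Parts I and IV, arXiv:2205.12212 and
arXiv:2410.10052.
\bibitem{I} A. Its, \emph{Asymptotics of solutions of the nonlinear Schr\"odinger
equation and isomonodromic deformations of systems of linear differential
equations}, Soviet Math. Dokl. 24 (1981).
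\bibitem{KVZ} R. Killip, M. Visan and X. Zhang, \emph{Low regularity conservation
laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{K} P. Koosis, \emph{Introduction to $H_p$ spaces}, Cambridge University
Press, 1998.
\bibitem{LS1} H. Lindblad and A. Soffer, \emph{A remark on long range scattering
for the nonlinear Klein-Gordon equation}, J. Hyperbolic Differ. Equ. 2 (2005).
\bibitem{LS2} H. Lindblad and A. Soffer, \emph{A remark on asymptotic completeness
for the critical nonlinear Klein-Gordon equation}, Lett. Math. Phys. 73 (2005).
\bibitem{O} F. Olver et al., \emph{NIST handbook of mathematical functions},
Cambridge University Press, 2010.
\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and
applications}, Ann. Sci. \'Ecole Norm. Sup. 42 (2009).
\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid
dynamics}, arXiv:1705.00331.
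\bibitem{St} A. Stingo, \emph{Global existence and asymptotics for quasi-linear
one-dimensional Klein-Gordon equations with mildly decaying Cauchy data}, Bull.
Soc. Math. France 146 (2018).
\bibitem{SW} J. Sylvester and D. Winebrenner, \emph{Linear and nonlinear inverse
scattering}, SIAM J. Appl. Math. 59 (1998).
\end{thebibliography}
\end{document}
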